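\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\Hd}{\mathcal H^2}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Enclosed surfaces of maximal affine area]{Uniqueness of enclosed convex surfaces of maximal affine area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every convex body in $\R^3$ contains exactly one convex body of maximal affine surface area. This extends a planar theorem of B\'ar\'any to three dimensions. We also show that a smooth convex body in $\R^3$ has larger affine surface area than all its proper convex subsets if and only if its affine mean curvature is nonnegative. The proofs rest on a priori estimates for a singular fourth order equation of Abreu type.
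\end{abstract}
\maketitle

\section{Introduction and statements of the main results}

In this paper, we consider the following problem for a convex body $\Omega\subset\R^3$:
\begin{equation}\label{P}
\text{maximize}\quad \A(K)=\int_{\p K}\K^{1/4}\,d\Hd\quad\text{among all convex bodies }K\subset\Omega .
\end{equation}
A convex body is a compact convex set with nonempty interior, and $\K$ is the Gauss curvature of $\p K$, which exists almost everywhere. We assume no regularity of $\Omega$. The affine surface area $\A$ is upper semicontinuous and satisfies the affine isoperimetric inequality $\A(K)^2\le 12\pi|K|$; see \cite{Lu}. Hence \eqref{P} has a maximizer. Our concern is whether it has only one.

The problem comes from the study of limit shapes. B\'ar\'any \cite{B1} proved that its planar version has a unique maximizer. That maximizer is the limit shape of the convex lattice polygons in $\Omega$ \cite{B1}, and also of random points of $\Omega$ conditioned to be in convex position \cite{B2}. In dimensions three and higher the problem was studied in \cite{STW,Sch,GHSW}, and to our knowledge uniqueness has remained open. In $\R^3$, Sheng, Trudinger and Wang \cite{STW} proved that maximizers are $C^{1,\alpha}$, and $C^{1,1}$ when $\Omega$ is uniformly convex. If $\Omega$ is of elliptic type, then $\Omega$ itself is a maximizer, and Schneider \cite{Sch} showed that it is the only one. For smooth bodies, elliptic type means that the affine principal curvatures are nonnegative.

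We call a convex body \emph{smooth} if its boundary is $C^\infty$ and has positive curvature. Where $\p K$ is the graph of a convex function $u$, its affine mean curvature $H$ is given by
\begin{equation}\label{AMC}
U^{ij}w_{ij}=-6H,\qquad w=(\det D^2u)^{-3/4}.
\end{equation}
Here $U=(U^{ij})$ is the cofactor matrix of $D^2u$, repeated indices are summed, and $H=1$ on the unit sphere. Thus \eqref{P} is an obstacle problem for a Monge--Amp\`ere equation coupled with its linearization.

The known uniqueness arguments use concavity. Affine perimeter is concave under Minkowski addition in the plane. This fails in $\R^3$, where $\A$ is homogeneous of degree $3/2$. Affine area is concave on graphs with fixed boundary data \cite{TW}, but two closed surfaces are not graphs over a common domain. Calabi \cite{Ca} proved that surfaces with $H=0$ have negative second variation. However, this is an infinitesimal statement, and on the contact set of a maximizer $H$ is in general only a measure.

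We replace the constraint by a logarithmic barrier, in the spirit of the approximation of convexity constraints by Abreu type equations \cite{CR,Le1}. Let $h=h_K$ be the support function of $K$. For $\psi\in C^\infty(\Sp)$, $q\in C^\infty(\R^3)$, $\e>0$ and $\delta\in\R$, we set
\begin{equation}\label{J}
J(K)=\A(K)+\e\int_{\Sp}\log(\psi-h)\,d\theta+\delta\int_K q\,dX
\end{equation}
on the compact convex sets with $h\le\psi$. The Euler--Lagrange equation of $J$ is
\begin{equation}\label{EL}
\frac32H=\frac{\e\,\K}{\psi-h}-\delta q\quad\text{on }\p K,\qquad h<\psi ,
\end{equation}
where $\psi$ and $h$ are evaluated at the outer normal. In view of \eqref{AMC}, this is a singular equation of Abreu type, whose right-hand side depends on the Hessian. We need two estimates for its solutions, both uniform as $\e\to0$:
\begin{enumerate}
\item[(i)] an upper bound for $\K$, together with integral bounds for the principal curvatures;
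\item[(ii)] strict negativity of the second variation of $J$ at every solution whose affine area is not small.
\end{enumerate}

Our approach to (i) shares some features with Le's treatment of singular Abreu equations \cite{Le1,Le2}. There the multiplier $|x|^2$ produces the term $\tr U$, which equals $\Delta u$ in two variables and absorbs the Hessian-dependent terms in the maximum principle. The resulting determinant bounds hold for a whole class of right-hand sides, and the small parameter in the equation is fixed only afterwards. We proceed in the same order. The identity $\tr U=\Delta u$ bounds $\K$ in terms of a lower bound for $H$ alone; this pointwise estimate is due to Trudinger and Wang \cite[Remark 4.1]{TW}. The multiplier $|x|^2$ bounds the integral of $w\tr U$. We then choose $\e$ so that $\e\K^{3/4}\le1$. This is the condition under which the barrier dominates the unfavorable term in Calabi's second variation formula, extended to $H\ne0$, and it leads to (ii).

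Our main result is the following.

\begin{thm}\label{main}
For every convex body $\Omega\subset\R^3$, problem \eqref{P} has exactly one maximizer $K_\Omega$. Its boundary and its support function are of class $W^{2,p}$ for every $p<\infty$. In particular, $K_\Omega$ is strictly convex and $\p K_\Omega$ is $C^{1,\alpha}$ for every $\alpha<1$.
\end{thm}

\begin{rem}
It follows that $K_\Omega$ is invariant under every affine symmetry of $\Omega$. Our proof uses in several places that $\p K$ is two-dimensional. It leaves open the uniqueness question in $\R^d$ for $d\ge4$.
\end{rem}

The second result says that the first order conditions for \eqref{P} are sufficient, although the problem is not concave.

\begin{thm}\label{char}
Let $\Omega\subset\R^3$ be a convex body and let $K\subset\Omega$ be a smooth convex body. Then $K=K_\Omega$ if and only if
\[
H\ge0\ \text{ on }\p K\qquad\text{and}\qquad H=0\ \text{ on }\p K\cap\operatorname{int}\Omega .
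\]
In particular, a smooth convex body $K$ satisfies $\A(K')<\A(K)$ for all convex bodies $K'\subsetneq K$ if and only if $H\ge0$.
\end{thm}

\begin{rem}
The last assertion extends Winternitz's monotonicity theorem for ellipsoids. For smooth bodies in $\R^3$, it replaces the hypothesis of elliptic type in \cite{Sch} by the sharp condition that the sum of the two affine principal curvatures be nonnegative.
\end{rem}

Both theorems follow from a uniqueness and stability statement for \eqref{EL}.

\begin{prop}\label{key}
Let $R\ge1$ and $a>0$. There are constants $\e_0,c>0$, depending only on $R$ and $a$, with the following property. Assume that
\[
0<\e\le\e_0,\qquad|\delta|\le\e_0,\qquad\psi\le R,\qquad|q|+|Dq|\le1,\qquad\sup J\ge a .
\]
Then $J$ has a unique maximizer $K$. It is smooth, and it is the only smooth solution of \eqref{EL} with $J\ge a$. Moreover, for every $\chi\in C^\infty(\Sp)$,
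\begin{equation}\label{stab}
\frac{d^2}{dt^2}\Big|_{t=0}J(h_K+t\chi)\le-c\,\sup\big(\chi^2\K^{-1/2}\big).
\end{equation}
\end{prop}

Section \ref{proofs} contains the proofs of Proposition \ref{key} and of Theorems \ref{main} and \ref{char}.

\section{Proofs of the main results}\label{proofs}

A constant is called \emph{universal} if it depends only on $R$ and $a$. We begin with local estimates for graphs, then derive global estimates for closed surfaces, and finally turn to the barrier problem.

Let $u$ be convex and Lipschitz near the closure of a disc $\omega\subset\R^2$. Let $\mathcal S[u,\omega]$ be the set of convex functions that agree with $u$ outside $\omega$. This set is convex and compact, and
\[
A(v)=\int_\omega(\det D^2v)^{1/4}dx
\]
is concave and upper semicontinuous on it \cite[Section 2]{TW}. Here $D^2v$ is the almost everywhere defined Hessian. We use the following results of Trudinger and Wang.

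\begin{thm}[{\cite[Theorems 4.1, 4.2, 6.1 and 6.2]{TW}}]\label{TWthm}
Let $f\in L^\infty(\omega)$.
\begin{enumerate}
\item[(a)] Locally uniformly convex solutions of $U^{ij}w_{ij}=4f$ satisfy interior $W^{4,p}$ estimates for all $p<\infty$, and interior $C^{4,\alpha}$ estimates if $f\in C^\alpha$. The constants depend on $f$, the distance to $\p\omega$, a Lipschitz bound and the modulus of convexity.
\item[(b)] If $v$ maximizes $A(v)-\int_\omega fv$ over $\mathcal S[u,\omega]$, then on each smaller disc $v$ is a uniform limit of such solutions. If in addition $v$ is strictly convex, then $v$ is itself a locally uniformly convex $W^{4,p}_{\rm loc}$ solution.
\end{enumerate}
\end{thm}

We will combine (b) with a simple observation. Suppose that $v$ maximizes $A-N$ over $\mathcal S[u,\omega]$, and that the one-sided derivative of $N$ at $v$ in each direction $v'-v$ equals $\int f(v'-v)$. By concavity, as $t\downarrow0$,
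\begin{equation}\label{freeze}
A(v')-A(v)\le\frac{A(v+t(v'-v))-A(v)}{t}\le\frac{N(v+t(v'-v))-N(v)}t\longrightarrow\int_\omega f(v'-v).
\end{equation}
So $v$ also maximizes $A(v)-\int fv$.

In the next two lemmas we write $d=\det D^2u$, $\zeta=\log d$ and $(u^{ij})=(D^2u)^{-1}$. We use the two-dimensional relations
\[
\tr U=\Delta u\ge2d^{1/2},\qquad \tr(u^{ij})=\Delta u/d .
\]

\begin{lem}[{cf. \cite[Remark 4.1]{TW}}]\label{upper}
Let $u\in C^4(\overline{B_\varrho})$ satisfy $D^2u>0$, $|Du|\le\Lambda$ and $U^{ij}w_{ij}\le\Lambda$. Then $d\le C(\Lambda,\varrho)$ in $B_{\varrho/2}$.
\end{lem}

\begin{proof}
Let $L=u^{ij}\p_{ij}$. Since $w=e^{-3\zeta/4}$, we have
\[
L\zeta\ge\tfrac34u^{ij}\zeta_i\zeta_j-\tfrac43\Lambda d^{-1/4},\qquad L|Du|^2=2\Delta u+2Du\cdot D\zeta .
\]
For $b=3/(4\Lambda^2)$, the Cauchy--Schwarz inequality gives $2b|Du\cdot D\zeta|\le\frac34u^{ij}\zeta_i\zeta_j+b\Delta u$. Let $\eta=\varrho^2-|x|^2$. At the maximum point of $\zeta+b|Du|^2+2\log\eta$ we obtain
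\[
0\ge b\,\Delta u-\frac43\Lambda d^{-1/4}-\frac{C\,\Delta u}{d\,\eta^2}.
\]
As $\Delta u\ge2d^{1/2}$, this bounds $d\eta^2$ at that point, and therefore everywhere.
\end{proof}

\begin{lem}\label{strict}
Let $u_k\in C^4(\omega)$ satisfy $D^2u_k>0$ and $U^{ij}w_{ij}\le\Lambda$, and suppose that $u_k\to u$ locally uniformly. Then the Monge--Amp\`ere measure of $u$ has locally bounded density. If $\ell$ is affine and $\{u\le\ell\}$ is a compact subset of $\omega$, then $u$ is strictly convex in $\{u<\ell\}$.
\end{lem}

\begin{proof}
After shrinking $\omega$ we may assume that $|Du_k|\le C$ and, by Lemma \ref{upper}, that $d=\det D^2u_k\le C$. The first assertion follows from the weak continuity of Monge--Amp\`ere measures. In the rest of the proof, $d$, $\zeta$, $U$ and $w$ refer to $u_k$, and constants do not depend on $k$.

For large $k$, the function $s=(\ell-u_k)_+$ has compact support in $\omega$. Since $U$ is divergence free, $\int wU^{ij}\eta_{ij}\le\Lambda\int\eta$ for every compactly supported $C^2$ function $\eta\ge0$. Note that $wU^{ij}(u_k)_{ij}=2d^{1/4}\le C$. Taking $\eta=s^3$, as in \cite{Do}, we get $\int s\,wU^{ij}s_is_j\le C$. Taking $\eta=s^3|x|^2$, we then get
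\[
2\int s^3w\tr U\le C-12\int s^2wU^{ij}s_ix_j\le C+\int s^3w\tr U .
\]
Hence $d^{-3/4}\Delta u_k$ is bounded in $L^1_{\rm loc}(\{u<\ell\})$.

Next, multiply the differential inequality by $\eta^2d^{1/4}$, where $\eta$ is a cutoff function supported in $\{u<\ell\}$. This gives
\[
\frac3{16}\int\eta^2d^{-1/2}U^{ij}\zeta_i\zeta_j+\frac32\int\eta\,d^{-1/2}U^{ij}\zeta_i\eta_j\le C .
\]
Since $d^{-1/2}\tr U\le Cd^{-3/4}\Delta u_k$, the first integral is bounded. The least eigenvalue of $U$ is at least $d/\Delta u_k$, so
\[
|D(d^{-1/8})|\le\big(d^{-3/4}\Delta u_k\big)^{1/2}\big(d^{-1/2}U^{ij}\zeta_i\zeta_j\big)^{1/2}.
\]
Also $d^{-1/8}\le Cd^{-3/4}\Delta u_k$. Thus $d^{-1/8}$ is bounded in $W^{1,1}_{\rm loc}(\{u<\ell\})$.

We finish with the classical argument of Aleksandrov and Heinz. Suppose that $u$ is affine on a segment in $\{u<\ell\}$. After a rigid motion and the subtraction of an affine function, $u=0$ on $\{0\}\times[-2l,2l]$ and $[-2l,2l]^2\subset\{u<\ell\}$. On this square $|u_k|\le C|x_1|+\tau_k$, where $0<\tau_k\to0$. By the trace inequality, $\int_{-l}^ld^{-1/8}dx_2\le C$ for all $|x_1|\le l$. By H\"older's inequality and convexity,
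\[
c\le\Big(\int_{-l}^ld^{1/2}dx_2\Big)^2\le\int_{-l}^l\p_{11}u_k\,dx_2\int_{-l}^l\p_{22}u_k\,dx_2\le C(|x_1|+\tau_k)\int_{-l}^l\p_{11}u_k\,dx_2 .
\]
Integrating in $x_1$, we find that $\int_{[-l,l]^2}\p_{11}u_k\to\infty$. This contradicts $|Du_k|\le C$.
\end{proof}

We now recall the affine geometry of a smooth convex body $K$; see \cite{NS}. Parametrize $\p K$ by its outer normal, $X=X(\theta)$. Let $g_0$ and $\nabla_0$ be the round metric and connection of $\Sp$. The eigenvalues of $r=\nabla_0^2h+hg_0$ are the principal radii. Put $F=\K^{1/4}=(\det r)^{-1/4}$. The affine metric, its area element, the conormal and the outer affine normal are
\[
g=\frac rF,\qquad dA=F^{-3}d\theta=F\,d\Hd,\qquad\nu=\frac\theta F,\qquad\xi=F\theta+\nabla_0F .
\]
They satisfy $\nu\cdot\xi=1$, $\nu\cdot X_i=\nu_i\cdot\xi=0$ and $\nu_i\cdot X_j=g_{ij}$. The affine shape operator $S$ is defined by $d\xi=dX\circ S$, and $2H=\tr S$. From now on, $\nabla$, $\Delta$, $\dv$, tensor norms and the norms $\|\cdot\|_p$ refer to $g$. Integrals with no measure indicated are taken over $\p K$ with respect to $dA$. We identify symmetric forms with endomorphisms by means of $g$, and a circle denotes the trace-free part.

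There is a totally symmetric trace-free tensor $T$ such that the connections $\nabla^\pm=\nabla\pm T$ satisfy
\begin{equation}\label{structure}
\nabla^+dX=-g\,\xi,\qquad\nabla^-d\nu=-S\,\nu .
\end{equation}
In particular, $\Delta X=-2\xi$ and $\Delta\nu=-2H\nu$. The two connections are torsion free, dual to each other with respect to $g$, and preserve $dA$. Their Ricci tensors are $2Hg-S$ and $S$, respectively. The tensor $\nabla^+S$, with $S$ regarded as an endomorphism, is symmetric in its two arguments. The Gauss curvature of $g$ is
\begin{equation}\label{gauss}
\kappa=H+\tfrac12|T|^2 .
\end{equation}
For a function $\varphi$, we write $E^\pm=\nabla^\pm d\varphi$. Both forms have trace $\Delta\varphi$.

For $H=0$, the next lemma is a form of Calabi's theorem \cite{Ca}.

\begin{lem}\label{second}
Let $G(K)=\int_Kq\,dX$. Along $h+tF\varphi$, the derivatives at $t=0$ are
\begin{gather*}
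\A'=\frac32\int H\varphi,\qquad\A''=-\frac34Q(\varphi),\\
G'=\int q\varphi,\qquad G''=\int\big((Dq\cdot\xi+2qH)\varphi^2-q|\nabla\varphi|^2\big),
\end{gather*}
where
\begin{equation}\label{sos}
Q(\varphi)=\frac14\|\mathring E^+\|_2^2+\frac14\|\mathring E^-+2\varphi\mathring S\|_2^2+\frac12\int H|\nabla\varphi|^2-\int H^2\varphi^2 .
\end{equation}
\end{lem}

\begin{proof}
The operators
\[
\varphi\mapsto F^{-1}\big(\nabla_0^2(F\varphi)+F\varphi g_0\big)\qquad\text{and}\qquad\varphi\mapsto E^-+\varphi S
\]
have the same principal part. Both annihilate the components of $\nu$, whose $1$-jets form a basis at each point. So they are equal, that is, $r^{-1}r'=E^-+\varphi S$. Differentiating $\A=\int(\det r)^{3/4}d\theta$, we obtain the formula for $\A'$, and $\A''=-\frac34Q$ with
\begin{equation}\label{Qraw}
Q=\int|\mathring E^-+\varphi\mathring S|^2-\frac14\int(\Delta\varphi+2H\varphi)^2 .
\end{equation}
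Let $V=\nabla\varphi$ and
\[
I=\int(\Delta\varphi)^2,\qquad Y=\int H|V|^2,\qquad W=\int\mathring S(V,V).
\]
By duality of the connections, $\nabla^\pm V=E^\mp$. For either connection we have the identity
\[
\int\big((\dv V)^2-\tr(\nabla^\pm V)^2\big)=\int\operatorname{Ric}^\pm(V,V).
\]
This gives
\begin{equation}\label{boch}
\|\mathring E^+\|_2^2=\tfrac12I-Y-W,\qquad\|\mathring E^-\|_2^2=\tfrac12I-Y+W .
\end{equation}
By the symmetry of $\nabla^+S$, we have
\[
\dv\big((2H-S)V\big)=\langle2Hg-S,E^-\rangle=H\Delta\varphi-\langle\mathring S,\mathring E^-\rangle .
\]
Multiplying by $\varphi$ and integrating, we get
\begin{equation}\label{cod}
\int\varphi\langle\mathring S,\mathring E^-\rangle=\int H\varphi\Delta\varphi+Y-W .
\end{equation}
By \eqref{boch} and \eqref{cod}, the right-hand sides of \eqref{sos} and \eqref{Qraw} are both equal to
\[
\tfrac14I+Y-W+\int\big(\varphi^2|\mathring S|^2+H\varphi\Delta\varphi-H^2\varphi^2\big).
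\]

Finally, $G'=\int q(X)F\varphi\det r\,d\theta=\int q\varphi$. The point $X(\theta)$ moves with velocity $\varphi\xi+dX(V)$, and the logarithmic derivative of $\det r$ is $\Delta\varphi+2H\varphi$. The formula for $G''$ follows after one integration by parts.
\end{proof}

The following charts will be used twice. Suppose that $B_{r_0}(X_0)\subset K\subset B_R$. Given a point of $\p K$, choose coordinates in which it is the origin and $X_0$ lies on the positive vertical axis. Over the disc of radius $r_0/2$, the lower boundary of $K$ is the graph of a convex function $u$ with $|Du|\le4R/r_0$. If $K\subset B_R$ and $\A(K)\ge a/4$, then $|K|\ge c$ by the affine isoperimetric inequality, so $r_0$ can be taken universal.

\begin{lem}\label{geom}
There is a universal $\e_1\in(0,1]$ with the following property. Let $K\subset B_R$ be smooth, with $\A(K)\ge a/4$ and $H\ge-\e_1$. Move the origin to the center $X_0$ above, and put $\rho=\nu\cdot X=h/F$ and $\sigma=|\nabla X|$. Then, with universal constants,
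\begin{gather}
F\le C,\qquad c\le\rho\le C\sigma^2,\qquad c\,\sigma^{-2}g_0\le r\le\sigma^4g_0,\label{point}\\
\int\big(|H|+|H|\rho+|\xi|\big)\le C,\qquad\int\sigma^p\le C(p)\quad\text{for all }p<\infty .\label{integ}
\end{gather}
Moreover, $g$ satisfies the Sobolev inequality $\|\varphi-\bar\varphi\|_2\le C\|\nabla\varphi\|_1$, where $\bar\varphi$ is the mean of $\varphi$.
\end{lem}

\begin{proof}
The bound $F\le C$ follows from \eqref{AMC} and Lemma \ref{upper}. Since $r_0\le h\le2R$, the function $\rho$ is comparable to $1/F$, and $\rho\ge c$. We have $\sigma^2=F\tr r\ge2/F$ and $\det r=F^{-4}$. This proves \eqref{point}.

By \eqref{structure} and the relations preceding it,
\begin{equation}\label{rho}
\Delta\rho=2-2H\rho,\qquad X=\rho\,\xi+dX(\nabla\rho).
\end{equation}
So $\int H\rho=\A(K)\le C$, while $\int\rho=3|K|\le C$. As $H\ge-1$ and $\rho\ge c$, it follows that $\int(|H|+|H|\rho)\le C$. Integrating $\Delta\log\rho$, and using \eqref{gauss} with the Gauss--Bonnet theorem, we obtain
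\begin{equation}\label{energy}
\|\nabla\log\rho\|_2+\|T\|_2\le C .
\end{equation}

We next use the multiplier $|X|^2$. By \eqref{rho} and $\Delta X=-2\xi$, we have $\dv(\rho^{-2}\nabla X)=-2\rho^{-3}X$. Hence
\[
\dv\big(\rho^{-2}\nabla|X|^2/2\big)=\rho^{-2}\sigma^2-2\rho^{-3}|X|^2 .
\]
Multiply by $\rho^3$ and integrate by parts twice. Since $\dv(\rho^{-2}\nabla\rho^3)=3\Delta\rho$, we get
\[
\int\rho\,\sigma^2=\int|X|^2(5-3H\rho)\le C .
\]
This is the global form of the bound on $\int w\tr U$. In particular, $\|\sigma\|_2\le C$. By \eqref{rho},
\begin{equation}\label{xi}
|\xi|\le C+\sigma|\nabla\log\rho| ,
\end{equation}
and so $\int|\xi|\le C$.

Let $D_\tau\varphi$ denote the Euclidean gradient of $\varphi$ along $\p K$. The two singular values of $dX$ with respect to $g$ are at most $\sigma$, and their product is $d\Hd/dA$. Therefore $|D_\tau\varphi|\,d\Hd\le\sigma|\nabla\varphi|\,dA$. The surface $\p K$ is bi-Lipschitz to $\Sp$ with universal constants, and $dA\le C\,d\Hd$. The Euclidean Sobolev inequality on $\p K$ thus gives
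\[
\|\varphi-\bar\varphi\|_2\le C\int|D_\tau\varphi|\,d\Hd\le C\|\sigma\|_2\|\nabla\varphi\|_2 .
\]
So the first nonzero eigenvalue $\lambda_1$ of $g$ has a universal positive lower bound. By \eqref{gauss}, $\kappa\ge-\e_1$. Cheng's comparison theorem \cite{Ch} gives $\lambda_1\le C_0(\e_1+(\diam g)^{-2})$ with an absolute constant $C_0$. For $\e_1$ small and universal, we conclude that $\diam g\le C$.

We now have a lower curvature bound, an upper diameter bound and two-sided area bounds for $g$. These imply the stated Sobolev inequality \cite{Ga}, and hence Trudinger's exponential inequality (see \cite{SC}). In particular,
\begin{equation}\label{trud}
\int e^{p|\varphi-\bar\varphi|}\le C(p,\Lambda)\qquad\text{whenever }\|\nabla\varphi\|_2\le\Lambda .
\end{equation}
By \eqref{structure} and \eqref{xi},
\[
|\nabla\log\sigma|\le\frac{|\nabla^2X|}\sigma\le|T|+\frac{\sqrt2\,|\xi|}\sigma\le C\big(1+|T|+|\nabla\log\rho|\big),
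\]
and the right-hand side is bounded in $L^2$ by \eqref{energy}. The mean of $\log\sigma$ is bounded, because $\sigma\ge c$ and $\|\sigma\|_2\le C$. Applying \eqref{trud} to $\log\sigma$ completes the proof.
\end{proof}

We can now show that the first square in \eqref{sos} is coercive, up to a term that the barrier will supply.

\begin{lem}\label{coercive}
Under the hypotheses of Lemma \ref{geom}, every smooth function $\varphi$ satisfies
\[
\|\varphi\|_*:=\|\varphi\|_\infty+\|\nabla\varphi\|_2\le C\big(\|\mathring E^+\|_2+\|H\varphi\|_2\big),
\]
where $C$ is universal.
\end{lem}

\begin{proof}
By \eqref{point}, the metrics $g$ and $g_0$ and the Euclidean metric of $\p K$ are comparable up to fixed powers of $\sigma$. By \eqref{integ} and H\"older's inequality, we may pass between the corresponding $L^p$ norms with an arbitrarily small loss in the exponent.

Regard $Z(\theta)=D_\tau\varphi(X(\theta))$ as a vector field on $\Sp$. Then $\nabla_0Z=(D^2_\tau\varphi)\circ r$, where $D_\tau^2\varphi$ is the Riemannian Hessian for the Euclidean metric of $\p K$, viewed as an endomorphism. As a bilinear form, this Hessian differs from $\mathring E^+$ by a multiple of the second fundamental form, whose endomorphism is $r^{-1}$. Hence the trace-free part of the endomorphism $\nabla_0Z$ is bounded by $C\sigma^N|\mathring E^+|$ for a fixed $N$. Consequently,
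\[
\|(\nabla_0Z)^\circ\|_{L^{3/2}(d\theta)}\le C\|\mathring E^+\|_2 .
\]
On the round sphere, the operator $Z\mapsto(\nabla_0Z)^\circ$ has injective symbol. Its kernel consists of the closed conformal fields, which are the tangential parts $P^\top$ of the constant vectors $P\in\R^3$. By the elliptic $L^{3/2}$ estimate and the embedding $W^{1,3/2}\subset L^6$, there is $P$ such that
\[
\|Z-P^\top\|_{L^6(d\theta)}\le C\|\mathring E^+\|_2 .
\]
Now $Z-P^\top=D_\tau(\varphi-P\cdot X)$. The same bound therefore holds for this gradient in $L^3(d\Hd)$, and for $\nabla(\varphi-P\cdot X)$ in $L^2(dA)$. By Morrey's inequality on $\p K$, there is an affine function $\ell=P\cdot X+b$ with
\begin{equation}\label{near}
\|\varphi-\ell\|_*\le C\|\mathring E^+\|_2 .
\end{equation}

It remains to estimate $P$ and $b$. Since $\Delta\nu=-2H\nu$, we have $\int H\nu=0$. For $\alpha,\beta\in\{1,2,3\}$, the relations $\Delta X=-2\xi$ and $\langle\nabla\nu^\alpha,\nabla X^\beta\rangle=\delta^{\alpha\beta}-\nu^\alpha\xi^\beta$ give
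\[
2\int H\nu^\alpha X^\beta=\int\big(\delta^{\alpha\beta}-\nu^\alpha\xi^\beta\big)=2\int\nu^\alpha\xi^\beta .
\]
So $\int H\nu^\alpha X^\beta=\frac13\A(K)\delta^{\alpha\beta}$. It follows that
\[
\int H\ell\,\nu=\frac{\A(K)}3P,\qquad\int H\ell\rho=\A(K)\,b+P\cdot\int H\rho X .
\]
Since $|\nu|\le C\rho$, both left-hand sides are bounded by
\[
C\|H\varphi\|_2\|\rho\|_2+C\|\varphi-\ell\|_\infty\int|H|\rho .
\]
By \eqref{point}, \eqref{integ} and \eqref{near}, we obtain $|P|+|b|\le C(\|\mathring E^+\|_2+\|H\varphi\|_2)$. Finally, $\|\ell\|_*\le C(|P|+|b|)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
For $h\le\psi\le R$ we have $K\subset B_R$ and $\psi-h\le2R$. We take $\e_0\le\e_1$ so small that $J(K)\ge a/2$ implies $\A(K)\ge a/4$. Such a body contains a ball $B_{r_0}(X_0)$ of universal radius. If it is a smooth solution of \eqref{EL}, then $H\ge-\e_1$, so Lemmas \ref{geom} and \ref{coercive} apply.

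We will use the following fact:
\begin{equation}\label{gap}
h\le\psi,\quad\int_{\Sp}\frac{d\theta}{\psi-h}\le\Lambda\qquad\Longrightarrow\qquad\min(\psi-h)\ge c(\Lambda,R,\|\psi\|_{C^2})>0 .
\end{equation}
To see this, let the minimum $m$ be attained at $\theta_0$, and let $X\in K$ satisfy $X\cdot\theta_0=h(\theta_0)$. The smooth function $\psi-X\cdot\theta$ lies above $\psi-h$ and has its minimum $m$ at $\theta_0$. Hence $\psi-h\le m+C|\theta-\theta_0|^2$. Since $\Sp$ is two-dimensional, the integral in \eqref{gap} is at least $c\log(1/m)-C$.

\medskip
\noindent\emph{Step 1. Every smooth solution with $J\ge a/2$ satisfies \eqref{stab}.}
Let $\chi=F\varphi$, and set
\[
M=\frac{\e\K}{\psi-h}=\frac32H+\delta q .
\]
By Lemma \ref{second},
\[
-J''=\frac34Q(\varphi)+\int\frac{M^2\varphi^2}{\e F^3}-\delta G'' .
\]
The bound for $F$ in \eqref{point} is universal, so we may require that $\e_0F^3\le1$. Also $M^2\ge H^2-\delta^2$ and $H\ge-|\delta|$. By \eqref{integ}, $|G''|\le C\|\varphi\|_*^2$. Thus \eqref{sos} and Lemma \ref{coercive} give
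\[
-J''\ge\frac3{16}\|\mathring E^+\|_2^2+\frac14\|H\varphi\|_2^2-C|\delta|\,\|\varphi\|_*^2\ge c\|\varphi\|_*^2
\]
for $\e_0$ small. This proves \eqref{stab}.

The $L^2(d\theta)$ gradient of $J$ is a fourth order elliptic operator in $h$. Its linearization at such a solution is self-adjoint and negative definite, hence invertible from $C^{4,\alpha}(\Sp)$ to $C^\alpha(\Sp)$. By the implicit function theorem, these solutions are locally unique and depend smoothly on the data.

\medskip
\noindent\emph{Step 2. There is at most one smooth solution with $J\ge a$.}
Fix $\e$. For $t\in[0,1]$, let $J_t$ be the functional with data
\[
\psi_t=(1-t)\psi+tR,\qquad\delta_t=(1-t)\delta .
\]
We claim that the smooth solutions with $J_t\ge a/2$, $t\in[0,1]$, form a compact set in $C^\infty$. In this claim, constants may depend on $\e$, $\psi$ and $q$. By \eqref{integ},
\[
\e\int_{\Sp}\frac{d\theta}{\psi_t-h}=\int\frac MF\le C\int M\rho\le C .
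\]
So \eqref{gap} gives $\psi_t-h\ge c$, and then $H\le C$ by \eqref{EL}. Now $\Delta\rho\ge-C\rho$ by \eqref{rho}. Moser iteration, with the Sobolev inequality of Lemma \ref{geom}, yields $\rho\le C\|\rho\|_2\le C$. Hence $c\le\K\le C$. In two variables, a lower bound for the Hessian determinant and a Lipschitz bound give a modulus of convexity, by the theorem of Aleksandrov and Heinz. Theorem \ref{TWthm}(a) then bounds the local graphs in $W^{4,p}$. The right-hand side of \eqref{EL} is a smooth function of $x$, $u$, $Du$ and $D^2u$, so Schauder estimates bound all derivatives. This proves the claim.

Along a smooth branch $K_t$ of solutions,
\[
\frac d{dt}J_t(K_t)=\e\int_{\Sp}\frac{R-\psi}{\psi_t-h}\,d\theta-\delta\int_{K_t}q\ge-\e_0|B_R|\ge-\frac a4
\]
if $\e_0$ is small. By Step 1 and compactness, every solution with $J_0\ge a$ continues to a branch on $[0,1]$ with $J_t\ge3a/4$. By local uniqueness, two branches that meet must coincide. It therefore suffices to prove uniqueness at $t=1$.

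At $t=1$ we have $\psi\equiv R$ and $\delta=0$, so the problem is invariant under rotations. The derivative of a solution $h$ along a one-parameter group of rotations lies in the kernel of the linearization. By Step 1 it vanishes. Thus $h$ is a constant $s\in[r_0,R)$, and \eqref{EL} becomes
\[
s^{1/2}(R-s)=\tfrac23\e .
\]
For $\e_0$ small there is no root in $[r_0,R/3]$. The left-hand side is strictly decreasing on $[R/3,R]$. Hence $s$ is unique.

\medskip
\noindent\emph{Step 3. Maximizers of $J$ are strictly convex and have bounded curvature measure.}
The functional $J$ is upper semicontinuous on a compact family of convex sets, so it has a maximizer $K$, and $J(K)\ge a$. Compare $K$ with $X_0+(1-t)(K-X_0)$ and let $t\downarrow0$. Since $h-X_0\cdot\theta\ge r_0$, monotone convergence gives $\e r_0\int(\psi-h)^{-1}d\theta\le C$. By \eqref{gap}, $h<\psi$ everywhere.

Take the chart described above at a point of $\p K$, and let $\omega$ be a small disc centered at $0$. Each $v\in\mathcal S[u,\omega]$ is the lower boundary of a convex body $K_v$ that agrees with $K$ outside $\omega\times\R$. The difference $\A(K_v)-A(v)$ does not depend on $v$. Let $v_j$ maximize
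\[
A(v)+\delta\int_{K_v}q-j\int_\omega(u-v)_+^2\qquad\text{over }\mathcal S[u,\omega].
\]
Any limit $v$ of $(v_j)$ satisfies $v\ge u$, that is, $K_v\subset K$. By upper semicontinuity,
\[
\A(K_v)+\delta\int_{K_v}q\ge\A(K)+\delta\int_Kq .
\]
If $K_v\ne K$, then the barrier term is strictly larger for $K_v$, so $J(K_v)>J(K)$. This is impossible. Hence $v_j\to u$ uniformly.

By \eqref{freeze}, $v_j$ maximizes $A(v)-\int f_jv$ for the Lipschitz function
\[
f_j=\delta q(x,v_j)-2j(u-v_j)_+\le1 .
\]
Theorem \ref{TWthm}(b) and a diagonal argument show that, near $0$, the function $u$ is a uniform limit of $C^4$ uniformly convex functions with $U^{ij}w_{ij}\le4$. By Lemma \ref{strict}, the Monge--Amp\`ere measure of $u$ has bounded density near $0$.

Suppose that $\p K$ contains a segment. Then some face of $K$ has positive dimension. Center the chart at an extreme point of this face. That point is an extreme point of $K$ and an endpoint of a segment in $\p K$. For small $\varrho$, it can be strictly separated by a plane from the convex hull of the points of $K$ at distance at least $\varrho$ from it. The point $X_0$ lies on the other side of this plane. So the plane is the graph of an affine function $\ell$ with $u(0)<\ell(0)$ and $\{u\le\ell\}\subset B_\varrho$. By Lemma \ref{strict}, $u$ is strictly convex near $0$, a contradiction. Hence $K$ is strictly convex.

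\medskip
\noindent\emph{Step 4. Maximizers of $J$ are smooth solutions.}
Use the same charts, with $\omega$ so small that $h_{K_v}<\psi$ for all $v\in\mathcal S[u,\omega]$ and that the Monge--Amp\`ere measure of $u$ has bounded density in $\omega$. Then $u$ maximizes $A-N$, where
\[
N(v)=-\e\int_{\Sp}\log(\psi-h_{K_v})\,d\theta-\delta\int_{K_v}q .
\]
Let $\eta=v-u$. Since $K$ is strictly convex, each $\theta$ is a normal at exactly one point $X(\theta)$. If $X(\theta)=(x,u(x))$ with $x\in\omega$, then the derivative of $h_{K_{u+t\eta}}(\theta)$ at $t=0^+$ is $\theta_3\eta(x)$. Otherwise it is zero. The difference quotients are bounded by $\sup|\eta|$. The image of $d\theta$ under $\theta\mapsto x$ is dominated by the Monge--Amp\`ere measure of $u$. Therefore the derivative of $N$ at $u$ is $\int f\eta$, where
\[
f=\delta q-\frac{\e\K}{\psi-h}\in L^\infty(\omega).
\]
By \eqref{freeze} and Theorem \ref{TWthm}(b), $u$ is a locally uniformly convex $W^{4,p}_{\rm loc}$ solution of $U^{ij}w_{ij}=4f$. By \eqref{AMC}, this equation is \eqref{EL}. Schauder estimates show that $u$ is smooth.

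Thus every maximizer is a smooth solution with $J\ge a$. Steps 1 and 2 complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a smooth function $q$ with $|q|+|Dq|\le1$, and define
\[
\Phi(\delta)=\max_{K\subset\Omega}\Big(\A(K)+\delta\int_Kq\Big),
\]
where $K$ ranges over compact convex sets. Choose $R$ with $\Omega\subset B_{R-1}$, and let $a=\Phi(0)/4$. For small $\e$, choose a smooth function $\psi_\e$ with $h_\Omega+\e\le\psi_\e\le h_\Omega+2\e$. Let $\Phi_\e(\delta)$ be the maximum of the corresponding functional \eqref{J}.

The barrier term is at least $4\pi\e\log\e$ on subsets of $\Omega$, and it is always at most $4\pi\e\log(2R)$. Together with the upper semicontinuity of $\A$, this shows that $\Phi_\e(\delta)\to\Phi(\delta)$ as $\e\to0$. It also shows that $\Phi_\e(\delta)\ge2a$ for $|\delta|\le\delta_1:=\min\{\e_0/2,\,a/|B_R|\}$ and all small $\e$.

By Proposition \ref{key} and the implicit function theorem, the maximizer $K_{\e,\delta}$ depends smoothly on $\delta$ in this range. Indeed, the nearby solutions have $J\ge a$, so they are the maximizers. Write $\p_\delta h=F\varphi$. Then $\Phi_\e'=\int_{K_{\e,\delta}}q$ and $\Phi_\e''=\int q\varphi$. Differentiating the Euler--Lagrange equation in $\delta$ and testing with $F\varphi$, we find $-J''=\int q\varphi$. By \eqref{stab},
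\[
c\|\varphi\|_\infty^2\le\Phi_\e''\le C\|\varphi\|_\infty .
\]
Hence $\Phi_\e''\le C$, with $C$ independent of $\e$. In the limit,
\[
\Phi(\delta)+\Phi(-\delta)-2\Phi(0)\le C\delta^2\qquad\text{for }|\delta|\le\delta_1 .
\]

Let $K_0$ and $K_1$ be maximizers for \eqref{P}. Use $K_0$ as a competitor for $\Phi(\delta)$ and $K_1$ as a competitor for $\Phi(-\delta)$. This gives
\[
\delta\Big(\int_{K_0}q-\int_{K_1}q\Big)\le C\delta^2\qquad\text{for }|\delta|\le\delta_1 .
\]
So $\int_{K_0}q=\int_{K_1}q$. Since $q$ is arbitrary up to normalization, $K_0=K_1$.

Finally, every limit of $K_{\e,0}$ as $\e\to0$ solves \eqref{P}, so $K_{\e,0}\to K_\Omega$. By \eqref{point} and \eqref{integ}, the principal radii of $K_{\e,0}$ and their reciprocals are bounded in $L^p(d\theta)$ and in $L^p(d\Hd)$ for every $p<\infty$, uniformly in $\e$. The $W^{2,p}$ bounds for the support function and for the local graphs pass to the limit. The remaining assertions follow from the Sobolev embedding theorem, since a body with $C^1$ support function is strictly convex.
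\end{proof}

\begin{proof}[Proof of Theorem \ref{char}]
Suppose that $K=K_\Omega$. The variation $h+tF\varphi$ is admissible for small $t>0$ if $\varphi\le0$, or if $\varphi$ is supported in $\{h<h_\Omega\}$. This set contains the normals at all points of $\p K\cap\operatorname{int}\Omega$. The two conditions on $H$ now follow from $\A'=\frac32\int H\varphi$.

Conversely, assume these conditions. Let $\beta=\min\K/\diam\Omega$. For small $\e$, put
\[
q\equiv1,\qquad\delta=\beta\e,\qquad\psi=h+\frac{\e\K}{\frac32H+\delta}.
\]
Then $K$ solves \eqref{EL}, and $c\e\le\psi-h\le C$ with constants independent of $\e$. At a point where $H=0$ we have $\psi-h\ge\diam\Omega\ge h_\Omega-h$. A point where $H>0$ lies on $\p\Omega$, so $h=h_\Omega$ at its normal. Hence $\psi\ge h_\Omega$ everywhere.

As $\e\to0$, we have $J(K)\to\A(K)$. Likewise $J(K')\to\A(K')$ for every convex body $K'\subset\operatorname{int}\Omega$. Apply Proposition \ref{key} with $a=\A(K)/2$ and a fixed large $R$. For small $\e$, it shows that $K$ is the maximizer of $J$. Therefore $\A(K')\le\A(K)$. By dilation, this inequality holds for all convex bodies $K'\subset\Omega$. Theorem \ref{main} gives $K=K_\Omega$. The last assertion of the theorem is the case $\Omega=K$.
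\end{proof}

\begin{thebibliography}{99}
\bibitem{B1} I. B\'ar\'any, Affine perimeter and limit shape, \emph{J. Reine Angew. Math.} \textbf{484} (1997), 71--84.
\bibitem{B2} I. B\'ar\'any, Sylvester's question: the probability that $n$ points are in convex position, \emph{Ann. Probab.} \textbf{27} (1999), 2020--2034.
\bibitem{Ca} E. Calabi, Hypersurfaces with maximal affinely invariant area, \emph{Amer. J. Math.} \textbf{104} (1982), 91--126.
\bibitem{CR} G. Carlier and T. Radice, Approximation of variational problems with a convexity constraint by PDEs of Abreu type, \emph{Calc. Var. Partial Differential Equations} \textbf{58} (2019), no. 170.
\bibitem{Ch} S.-Y. Cheng, Eigenvalue comparison theorems and its geometric applications, \emph{Math. Z.} \textbf{143} (1975), 289--297.
\bibitem{Do} S. K. Donaldson, Interior estimates for solutions of Abreu's equation, \emph{Collect. Math.} \textbf{56} (2005), 103--142.
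\bibitem{Ga} S. Gallot, In\'egalit\'es isop\'erim\'etriques et analytiques sur les vari\'et\'es riemanniennes, \emph{Ast\'erisque} \textbf{163--164} (1988), 31--91.
\bibitem{GHSW} O. Giladi, H. Huang, C. Sch\"utt and E. M. Werner, Constrained convex bodies with extremal affine surface areas, \emph{J. Funct. Anal.} \textbf{279} (2020), 108531.
\bibitem{Le1} N. Q. Le, Singular Abreu equations and minimizers of convex functionals with a convexity constraint, \emph{Comm. Pure Appl. Math.} \textbf{73} (2020), 2248--2283.
\bibitem{Le2} N. Q. Le, On singular Abreu equations in higher dimensions, \emph{J. Anal. Math.} \textbf{144} (2021), 191--205.
\bibitem{Lu} E. Lutwak, Extended affine surface area, \emph{Adv. Math.} \textbf{85} (1991), 39--68.
\bibitem{NS} K. Nomizu and T. Sasaki, \emph{Affine Differential Geometry}, Cambridge University Press, 1994.
\bibitem{SC} L. Saloff-Coste, \emph{Aspects of Sobolev-Type Inequalities}, Cambridge University Press, 2002.
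\bibitem{Sch} R. Schneider, Affine surface area and convex bodies of elliptic type, \emph{Period. Math. Hungar.} \textbf{69} (2014), 120--125.
\bibitem{STW} W. Sheng, N. S. Trudinger and X.-J. Wang, Enclosed convex hypersurfaces with maximal affine area, \emph{Math. Z.} \textbf{252} (2006), 497--510.
\bibitem{TW} N. S. Trudinger and X.-J. Wang, The affine Plateau problem, \emph{J. Amer. Math. Soc.} \textbf{18} (2005), 253--289.
\end{thebibliography}

\end{document}
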